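\documentclass{amsart}

\usepackage{amssymb}
\usepackage{enumerate}

\title{Smooth invariance of quilt counts for wrinkled fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\def\HF{\operatorname{HF}}
\def\ind{\operatorname{ind}}
\def\Int{\operatorname{Int}}
\def\SU{\operatorname{SU}}
\def\PU{\operatorname{PU}}
\def\SO{\operatorname{SO}}
\def\Z{\mathbb{Z}}
\def\CP{\mathbb{CP}}
\def\p{\mathfrak{p}}
\def\bA{\mathbf{A}}
\def\bB{\mathbf{B}}
\def\bC{\mathbf{C}}
\def\bL{\mathbf{L}}

\begin{document}

\begin{abstract}
A wrinkled fibration with connected fibers, together with a $\PU(r)$-bundle whose degree on the fibers is prime to $r$, determines a count of pseudoholomorphic quilts in moduli spaces of flat connections.
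This count is a nonabelian counterpart of Perutz's Lagrangian matching invariant.
In this paper, we prove that modulo $2$ it depends only on the bundle and the homotopy class of the fibration, in every rank and with no restriction on the genera of the fibers.
We thus obtain invariants of smooth $4$-manifolds, which extend the Floer field theory of Wehrheim and Woodward to dimension four.
The proof rests on a uniqueness theorem for isomorphisms between sequences of Lagrangian correspondences.
As an application, we obtain invariants of Williams diagrams, and we show that they distinguish homeomorphic $4$-manifolds.
\end{abstract}

\maketitle

\section{Introduction}

Auroux, Donaldson and Katzarkov \cite{ADK} extended the theory of Lefschetz pencils to near-symplectic $4$-manifolds by admitting circles of fold singularities.
Perutz \cite{P1}, \cite{P2} used the resulting broken Lefschetz fibrations to define the {\it Lagrangian matching invariant}.
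Generalizing a construction of Donaldson and Smith \cite{DS}, he replaced each fiber by a symmetric product and each fold by a Lagrangian correspondence, and he counted pseudoholomorphic sections.
Much of the later work on these fibrations was motivated by the problem of showing that a count of this kind is independent of the fibration.
Lekili \cite{Lek} introduced a set of moves on wrinkled fibrations for this purpose.
Williams \cite{Wil} and Gay and Kirby \cite{GK} proved that homotopic fibrations are joined by such moves.

A parallel line of work describes fibrations by curves on a surface.
Williams \cite{Wil2} encoded every closed oriented $4$-manifold by a cyclic sequence of vanishing cycles.
Hayano \cite{Hay} determined how this sequence changes under stabilization, and Behrens and Hayano \cite{BH} treated further moves.
Hayano found that an $R_2$-move is not determined by its picture in the base.
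In large genus, successive $R_2$-moves can change the monodromy by any element of an infinite subgroup of the mapping class group.
One picture therefore stands for infinitely many moves, and a proof of invariance has to deal with all of them.

Perutz's construction has a nonabelian version, in which symmetric products are replaced by moduli spaces of flat connections.
Wehrheim and Woodward \cite{WWfield} developed it for surfaces and $3$-manifolds.
Wehrheim \cite{Weh} proposed to extend it to $4$-manifolds by reading a generic map to a surface as a quilt, subject to relations which remained to be verified.
In related theories, Horton \cite{Hor} and Cazassus \cite{Caz} constructed maps for $4$-dimensional cobordisms from handle decompositions.
To our knowledge, invariance of the count attached to a fibration has not been proved.

The main purpose of this paper is to prove this invariance with coefficients in $\Z/2$.
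Let $f:X\to B$ be a generic purely wrinkled fibration with connected fibers over a compact surface, and let $P$ be a $\PU(r)$-bundle on $X$ whose degree on the fibers is prime to $r$.
We will define a quilt count $\Phi(f,P)$ and show that {\it it is unchanged by every homotopy of $f$ relative to the boundary} (Theorem \ref{thm_main}).
It is a linear map between the Floer groups which \cite{WWfield} assigns to the boundary $3$-manifolds, and it satisfies a gluing law.
For closed $X$ we obtain a diffeomorphism invariant $I(X,\alpha,P)\in\Z/2$, where $\alpha$ is a homotopy class of maps to $S^2$.
It can be read from a Williams diagram (Corollary \ref{cor_Williams}), and it detects exotic smooth structures (Corollary \ref{cor_exotic}).

The proof does not compute the effect of any move on vanishing cycles.
We attach to each cusp and each crossing the class of lowest degree in its Floer group, the degree being a real number built from index and energy.
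Both sides of every move are then isomorphisms between the same two sequences of correspondences, and we show that both are the class of lowest degree (Theorem \ref{thm_unique}).
The degree is the one underlying Oh's spectral sequence \cite{Oh}, \cite{BC}.
Extremal generators are used in a similar way in Heegaard Floer theory and in \cite{Hor}, \cite{Caz}, and Hendricks and Lipshitz \cite{HL} use rigidity of bordered bimodules to identify maps.
The analytic foundations are quoted from the work of Wehrheim and Woodward.

There are three things which we do not prove.
We do not treat orientations, so our counts are not integers.
We do not identify them with Donaldson invariants, as the Atiyah--Floer philosophy suggests, or show that they are independent of $\alpha$.
Finally, we use simple connectivity of the moduli spaces, so the theorem does not cover Perutz's original invariant.

In Section \ref{sec_prelim}, we will fix notation and state the results which we quote.
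Sections \ref{sec_lowest} and \ref{sec_main} contain the main arguments: the uniqueness theorem is proved in the former, and the invariance in the latter.
In Section \ref{sec_small}, we will compute the invariant for fibrations with sphere or torus fibers.
Section \ref{sec_appl} contains the applications.

\section{Preliminaries}\label{sec_prelim}

Throughout the paper, $X$ is a compact, connected, oriented, smooth $4$-manifold and $B$ is a compact, connected, oriented surface.
Floer groups have coefficients in $\Z/2$ and are regarded as ungraded.

\subsection{Wrinkled fibrations}

By a {\it fold} and a {\it cusp} we mean singularities with the respective local forms
\[
(t,x,y,z)\mapsto (t,x^2+y^2-z^2),\qquad (t,x,y,z)\mapsto (t,x^3-3tx+y^2-z^2).
\]

\begin{defn}
A smooth map $f:X\to B$ is called a {\it good fibration} if it satisfies the following conditions:
\begin{enumerate}
\item $f^{-1}(\partial B)=\partial X$, and $f|_{\partial X}:\partial X\to\partial B$ is a Morse function with distinct critical values,
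\item all the singularities of $f$ are folds or interior cusps,
\item $f$ is injective on its singular set, except for finitely many transverse double points of folds,
\item every fiber is non-empty and connected.
\end{enumerate}
\end{defn}

These are the fiber-connected indefinite Morse $2$-functions of \cite{GK}.
We regard the set $\Gamma_f\subset B$ of critical values as a graph, some of whose edges may be circles.
Its {\it vertices} are the images of the cusps and the double points, which we call {\it crossings}.

The genus of the fiber changes by one across an edge, and the vanishing cycle on the higher side is non-separating.
At a cusp, the two vanishing cycles in the higher fiber intersect transversely once.
At a crossing, the two vanishing cycles in the highest fiber are disjoint.
Their union is non-separating, since the lowest fiber is connected.

\subsection{Several homotopies of fibrations}

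\begin{thm}[Gay--Kirby \cite{GK}]\label{thm_GK}
\begin{enumerate}
\item[$\mathrm{(1)}$] Let $f':X\to B$ be surjective on fundamental groups.
Suppose that it restricts to a Morse function $\partial X\to\partial B$ with distinct critical values, no local extrema, and non-empty connected fibers.
Then $f'$ is homotopic relative to $\partial X$ to a good fibration.
\item[$\mathrm{(2)}$] Two good fibrations which are homotopic relative to $\partial X$ are joined by a generic homotopy $f_t$ without definite folds, all of whose fibers are non-empty and connected.
\end{enumerate}
\end{thm}

In (2), the map $f_t$ is good for all but finitely many $t$.
At each exceptional time, one of the following moves or its inverse takes place over a single interior point of $B$:
\begin{enumerate}[(a)]
\item a {\it birth}, which creates a circle with two cusps,
\item a {\it merge}, in which two cusps meet and leave two arcs of folds,
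\item a {\it flip}, which creates two cusps and a crossing on an edge,
\item a cusp passes through an edge,
\item an {\it $R_2$-move}, which creates two crossings between two edges,
\item an {\it $R_3$-move}, in which three edges pass through a triple point.
\end{enumerate}

\subsection{Flat connections and Lagrangian correspondences}

Fix $\tau>0$.
We call a closed symplectic manifold $(M,\omega)$ {\it admissible} if it is connected and simply connected, $[\omega]=2\tau c_1(M)$, and $c_1(M)$ is divisible by $2$.
We call a closed Lagrangian correspondence $L\subset M^-\times M'$ between such manifolds {\it admissible} if it is connected and simply connected.
Such an $L$ is orientable and monotone, and its Maslov numbers are divisible by $4$.
The empty manifold and the empty correspondence are also declared admissible.

The composition of $L'\subset M_0^-\times M_1$ and $L''\subset M_1^-\times M_2$ is {\it embedded} if the fiber product $L'\times_{M_1}L''$ is transverse and projects injectively to $M_0\times M_2$.
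The image is then a Lagrangian submanifold diffeomorphic to the fiber product.

We fix $r\geq 2$ and a principal $\PU(r)$-bundle $P\to X$, and we put $G=\SU(r)$.
For a compact submanifold $Y\subset X$, let $M(Y)$ be the space of flat connections on $P|_Y$ modulo sections of $P\times_{\mathrm{Ad}}G$.
We say that $P$ is {\it coprime} on a closed oriented surface if its degree there generates $\Z/r$.
We use the following facts from \cite{AB} and \cite{WWfield}.

\begin{enumerate}
\item[(M1)] Let $\Sigma$ be a connected surface of genus $g$ on which $P$ is coprime.
Holonomy identifies $M(\Sigma)$ with $R_g/G$, where
\[
R_g=\Bigl\{(A_1,B_1,\ldots,A_g,B_g)\in G^{2g}\ \Big|\ \prod_i[A_i,B_i]=\zeta\Bigr\}
\]
and $\zeta$ generates the center of $G$.
At every point of $R_g$, the stabilizer is the center and the product of commutators is a submersion.
With the Atiyah--Bott form, $M(\Sigma)$ is admissible for a constant $\tau$ independent of $g$.
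It is empty if $g=0$, and it is a point if $g=1$.

\item[(M2)] For a cobordism $Y\subset X$ between two such surfaces, let $L(Y)$ be the image of $M(Y)$ in $M(\partial_-Y)^-\times M(\partial_+Y)$.
If $Y$ is a product, $L(Y)$ is the graph of a symplectomorphism.
Suppose that $Y$ is obtained from $\Sigma\times I$ by attaching a $2$-handle along a non-separating curve $c$, and let $A_1$ be the holonomy along $c$.
Then $L(Y)$ is Lagrangian, and it is the graph of the $G$-bundle
\[
K_c=\{A_1=z\}/G\longrightarrow M(\partial_+Y)
\]
which forgets $A_1$ and $B_1$.
Here $z$ is a central element determined by $P$.

\item[(M3)] If $Y$ is the union of two cobordisms along such a surface, then $L(Y)$ is the set-theoretic composition of their correspondences.
An isotopy of $Y$ in $X$ induces symplectomorphisms of the moduli spaces of the boundary surfaces, and these preserve $L(Y)$.
\end{enumerate}

Let $f$ be a good fibration such that $P$ is coprime on one, and hence every, regular fiber.
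The spaces $M(f^{-1}(b))$ form a local system of symplectic manifolds over $B\setminus\Gamma_f$.
Each edge carries a locally constant family of admissible correspondences, given by the preimages of short transverse arcs.
An oriented arc $\gamma$ which is transverse to the edges and misses the vertices thus determines a sequence $\bL(\gamma)$ of correspondences.

\begin{lem}\label{lem_compose}
\begin{enumerate}
\item[$\mathrm{(1)}$] Suppose that the genus of the fibers along $\gamma$ first decreases and then increases, where either part may be absent.
Then $\bL(\gamma)$ can be reduced to $L(f^{-1}(\gamma))$ by successive compositions, each of which is embedded and admissible.
\item[$\mathrm{(2)}$] Suppose that $\gamma$ is a short arc near a vertex which crosses two of its edges, and that the genus is highest in the middle.
Then the composition of the two members of $\bL(\gamma)$ is embedded and admissible, and it equals $L(f^{-1}(\gamma))$.
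\end{enumerate}
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem_compose}]
The composites are identified by (M3), so we only have to prove that they are embedded and admissible.

(1) Let $L'\subset M_0^-\times M_1$ be the graph of a $G$-bundle $K\to M_1$ with $K\subset M_0$, and let $L''$ be any admissible correspondence starting at $M_1$.
The fiber product is transverse because $L'\to M_1$ is a submersion.
It projects injectively because the point of $M_1$ is determined by the point of $M_0$.
It is a $G$-bundle over $L''$, so it is admissible.
The same holds for the transposed situation.
We can therefore compose $\bL(\gamma)$ one member at a time, starting from the lowest fiber.

(2) Let $g$ be the middle genus and let $c,d$ be the vanishing cycles.
The fiber product is $K_c\cap K_d$.
We can assume that the holonomies along $c$ and $d$ are $A_1$ and $B_1$ at a cusp, and $A_1$ and $A_2$ at a crossing.
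We put $k=1$ in the first case and $k=2$ in the second.

Over a point of $K_c\cap K_d$ the first $k$ commutators are trivial, so the remaining coordinates form a point $\rho\in R_{g-k}$.
The product of the remaining commutators is a submersion at $\rho$.
Hence the first $2k$ coordinates define a map $R_g\to G^{2k}$ which is a submersion there, and $K_c$ is transverse to $K_d$.

At a cusp, $K_c\cap K_d$ projects diffeomorphically to each of the two outer moduli spaces.
At a crossing, it is a $G\times G$-bundle over $R_{g-2}/G$ with fiber coordinates $(B_1,B_2)$.
Its two projections record the conjugacy classes of $(B_2,\rho)$ and $(B_1,\rho)$.
Since the stabilizer of $\rho$ is central, these determine the class of $(B_1,B_2,\rho)$.
In both cases the composition is embedded and admissible.
\end{proof}

\subsection{Pseudoholomorphic quilts}

A cyclic sequence $\bL$ of admissible correspondences has a quilted Floer cohomology group $\HF(\bL)$ \cite{WWqfc}.
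It is zero if some member is empty.
For two sequences $\bA,\bB$ from $M$ to $M'$, we denote by $\HF(\bA,\bB)$ the group of the cyclic sequence formed by $\bB$ and the transpose of $\bA$.

A {\it quilted surface} is a closed oriented surface with finitely many punctures, divided into {\it patches} by disjoint {\it seams}, which are circles or arcs running between punctures.
The patches are labeled by admissible manifolds and the seams by admissible correspondences.
Each puncture is an incoming or an outgoing end, and it determines a cyclic sequence.
We quote three results of Wehrheim and Woodward.

\begin{enumerate}
\item[(Q1)] (\cite{WWquilts}, \cite{WWfun}.)
Counting pseudoholomorphic quilts of index zero defines a linear map from the tensor product of the Floer groups of the incoming ends to that of the outgoing ends.
It depends only on the labeled surface up to diffeomorphism, and gluing of ends corresponds to composition of maps.
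In particular, the elements of the groups $\HF(\bA,\bB)$ are the $2$-morphisms of a $2$-category.

\item[(Q2)] (\cite{WWqfc}, \cite{WWcomp}.)
Suppose that a cyclic sequence contains consecutive members $L',L''$ whose composition $L$ is embedded and admissible.
There is an isomorphism $\Psi$ from its Floer group to that of the shorter sequence in which $L$ replaces $(L',L'')$.
Take any regular Floer datum for the shorter sequence, and give the patch between $L'$ and $L''$ the zero Hamiltonian and a sufficiently small width.
Then the two complexes have the same generators, and $\Psi$ is induced by the identity.
A quilted cylinder for the shorter sequence has the same index as its lift which is constant across the extra patch.

\item[(Q3)] (\cite[\S 5]{WWquilts}.)
Suppose that a patch of a quilted surface is a strip between two ends, and that its seams $L',L''$ are as in (Q2).
Replace this strip by one seam labeled by $L$.
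Then the maps of (Q1) for the two surfaces correspond under the isomorphisms $\Psi$ at these ends.
\end{enumerate}

We write $u\cdot v\in\HF(\bA,\bC)$ for the composite of $u\in\HF(\bA,\bB)$ and $v\in\HF(\bB,\bC)$.
We write $1_{\bA}$ for the unit of $\HF(\bA,\bA)$.

We make two conventions.
First, a seam labeled by a diagonal may be inserted or erased, since for data which are smooth across it the solutions are the same.
In particular, we identify the empty sequence with the diagonal.
Second, a patch may carry a local system of manifolds and a seam a locally constant family of correspondences, in which case quilts are sections.
This amounts to additional seams labeled by graphs of symplectomorphisms, across which solutions continue smoothly.
The analysis is unchanged.
The relation between energy and index also persists: all the manifolds and correspondences are simply connected, so two sections with the same limits differ up to homotopy by spheres in the fibers.

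\section{Classes of lowest degree and uniqueness of isomorphisms}\label{sec_lowest}

Let $\bL$ be a cyclic sequence of non-empty admissible correspondences.
A Floer datum $\p$ consists of a width $\delta_j$, a Hamiltonian $H_j$ and an almost complex structure for each patch.
We put
\[
|\p|=\sum_j\int_0^{\delta_j}\max|H_j(t,\cdot)|\,dt.
\]
There are regular data with $|\p|$ arbitrarily small \cite{WWqfc}.

Any two generators $x,y$ of the Floer complex are joined by a smooth quilted cylinder $u$ with input $x$ and output $y$, by simple connectivity.
Let $\ind(u)$ be its index.
Let $E(u)$ be its topological energy, that is, its symplectic area corrected by the Hamiltonian terms.
Two such cylinders differ by spheres, and attaching a sphere changes $E$ by $\tau$ times the change of the index.
Moreover, both quantities are additive under concatenation.
Hence there is a real function $d_\p$ on the set of generators, unique up to an additive constant, such that
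\[
d_\p(y)-d_\p(x)=\ind(u)-E(u)/\tau .
\]
For a non-zero class $a\in\HF(\bL)$, we define
\[
\|a\|_\p=\min_{\xi}\ \max\{d_\p(x)\mid x\text{ occurs in }\xi\},
\]
where $\xi$ runs over the cocycles representing $a$.

\begin{lem}\label{lem_limit}
For non-zero classes $a,b\in\HF(\bL)$, the following limit exists:
\[
\nu(a,b)=\lim_{|\p|\to 0}\bigl(\|a\|_\p-\|b\|_\p\bigr).
\]
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem_limit}]
Let $\p,\p'$ be regular and let $\varepsilon>|\p|+|\p'|$.
We define the continuation map by a quilted cylinder on which we first turn off the Hamiltonians of $\p$, then change the widths and the almost complex structures, and finally turn on the Hamiltonians of $\p'$.
The curvature of this perturbation contributes at most $|\p|+|\p'|$ to the energy.
After a small generic change of the data, every solution therefore satisfies $E(u)\geq-\varepsilon$.

As above, $\ind(u)-E(u)/\tau$ depends only on the limits $x,y$ of a smooth map $u$ on this cylinder.
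We choose the constant in $d_{\p'}$ so that this number equals $d_{\p'}(y)-d_\p(x)$.
The index and $E$ are additive under gluing and invariant under deformation of the cylinder.
Hence the same normalization works for the continuation map in the opposite direction.

Continuation maps count solutions of index zero.
Thus $d_{\p'}(y)\leq d_\p(x)+\varepsilon/\tau$ whenever $y$ occurs in the image of $x$, and similarly with $\p$ and $\p'$ exchanged.
It follows that $\bigl|\|a\|_{\p'}-\|a\|_\p\bigr|\leq\varepsilon/\tau$, and the same holds for $b$.
This is the Cauchy condition for the limit.
\end{proof}

\begin{defn}
A non-zero class $a\in\HF(\bL)$ is called {\it the lowest class} if $\nu(b,a)>0$ for every $b\neq 0,a$.
If $\HF(\bL)=0$, we call $0$ the lowest class.
\end{defn}

A lowest class need not exist, but there is at most one.
The notion depends only on the cyclic sequence, and not on a way of dividing it into a source and a target.

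\begin{lem}\label{lem_Psi}
The isomorphism $\Psi$ of $\mathrm{(Q2)}$ preserves $\nu$.
In particular, $\Psi$ and $\Psi^{-1}$ send lowest classes to lowest classes.
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem_Psi}]
Let $\p$ be a regular datum for the shorter sequence, and let $\tilde\p$ be its extension described in (Q2).
Then $|\tilde\p|=|\p|$, and $\Psi$ is induced by the identity on generators.
Let $u$ be a quilted cylinder for the shorter sequence and $\tilde u$ its lift.
On the extra patch, $\tilde u$ factors through a curve and the Hamiltonian vanishes, so $E(\tilde u)=E(u)$.
The indices also agree.
We can therefore take $d_{\tilde\p}=d_\p$, and the lemma follows by letting $|\p|$ tend to zero.
\end{proof}

\begin{lem}\label{lem_unit}
For an admissible correspondence $L\subset M^-\times M'$, the unit $1_L$ is the lowest class of $\HF(L,L)$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem_unit}]
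We can assume that $\HF(L,L)\neq0$, so that $1_L\neq 0$.
Folding the cylinder identifies $\HF(L,L)$ with the ordinary Floer cohomology of $L$ in $M^-\times M'$.
The proof of Lemma \ref{lem_limit} applies to arbitrary Hamiltonians on this product, so we may use them to compute $\nu$.

Since $L$ is connected, it has a Morse function with a unique local minimum $x_0$.
We take as Hamiltonian an extension of $\varepsilon$ times this function, with the usual sign convention.
For small $\varepsilon$ the generators are the critical points.
Let $m(x)$ be the Morse index of $x$.
A nearly constant disk with one outgoing end at $x$ has index $m(x)$ and energy $O(\varepsilon)$ (see \cite{Oh}, \cite{BC}).
Hence every smooth disk $u$ with output $x$ satisfies
\[
\ind(u)-E(u)/\tau=m(x)+O(\varepsilon),
\]
and we can take $d_\p(x)=m(x)+O(\varepsilon)$.

The unit counts solutions with $\ind(u)=0$ and $E(u)\geq-O(\varepsilon)$.
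Their outputs have $m(x)=0$, so $1_L$ is represented by $x_0$.
Every representative of a class $b\neq 0,1_L$ contains a generator with $m(x)\geq 1$.
Thus $\nu(b,1_L)\geq1$.
\end{proof}

Let $(L',L'')$ and $L$ be as in (Q2).
We define
\[
\varphi=\Psi^{-1}(1_L)\in\HF((L',L''),L).
\]
Let $\bA$ be a sequence containing $(L',L'')$, and let $\bB$ be obtained from it by replacing this pair by $L$.
Horizontal composition of $\varphi$ with the units of the other members gives a class $\hat\varphi\in\HF(\bA,\bB)$.

\begin{lem}\label{lem_mult}
For every sequence $\bC$ with the same endpoints, the maps
\[
\HF(\bC,\bA)\ni x\mapsto x\cdot\hat\varphi\in\HF(\bC,\bB),\qquad
\HF(\bB,\bC)\ni x\mapsto\hat\varphi\cdot x\in\HF(\bA,\bC)
\]
are equal to $\Psi$ and $\Psi^{-1}$, respectively.
In particular, $\hat\varphi$ is invertible.
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem_mult}]
Each product is defined by a quilted pair of pants with inputs $x$ and $\varphi$.
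The patch between $L'$ and $L''$ is a strip.
In the first case it joins the two inputs, and in the second it joins the input $\varphi$ to the output.
Removing it replaces $\varphi$ by $\Psi(\varphi)=1_L$.
By (Q3) we obtain $x\cdot\hat\varphi=\Psi(x)$ in the first case and $\Psi(\hat\varphi\cdot x)=x$ in the second.
Multiplication by $\hat\varphi$ is thus bijective for every $\bC$, so $\hat\varphi$ is invertible.
\end{proof}

\begin{defn}
A composite of classes of the form $\hat\varphi$ or $\hat\varphi^{-1}$ is called a {\it standard isomorphism}.
A sequence $\bA$ is called {\it simple} if there is a standard isomorphism from a sequence of length one to $\bA$.
\end{defn}

Standard isomorphisms are closed under inversion, under composition, and under horizontal composition with units.
We eventually obtain the following theorem.

\begin{thm}\label{thm_unique}
Let $\bA$ be a simple sequence.
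Then every standard isomorphism $u\in\HF(\bA,\bB)$ is the lowest class of $\HF(\bA,\bB)$.
In particular, any two standard isomorphisms from $\bA$ to $\bB$ are equal.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm_unique}]
We take an admissible correspondence $L$ and a standard isomorphism $w\in\HF(L,\bA)$.
By Lemma \ref{lem_mult}, right multiplication by $w\cdot u$ is a composite of maps $\Psi^{\pm1}$ from $\HF(L,L)$ to $\HF(L,\bB)$.
By Lemmas \ref{lem_Psi} and \ref{lem_unit}, it sends $1_L$ to the lowest class.
Hence $w\cdot u$ is the lowest class of $\HF(L,\bB)$.

Left multiplication by $w$, from $\HF(\bA,\bB)$ to $\HF(L,\bB)$, is also a composite of maps $\Psi^{\pm1}$.
It sends $u$ to the lowest class, so $u$ is the lowest class by Lemma \ref{lem_Psi}.
\end{proof}

\section{Relation between quilt counts and homotopies of fibrations}\label{sec_main}

Let $f:X\to B$ be a good fibration such that $P$ is coprime on its regular fibers.
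We puncture $B$ at the vertices of $\Gamma_f$ and attach a cylindrical end to each boundary circle.
The components of $B\setminus\Gamma_f$ are the patches, the edges are the seams, and the labels are the moduli spaces and correspondences of Section \ref{sec_prelim}.
We denote this quilted surface by $Q(f,P)$.
The vertices are incoming ends, and each boundary circle is declared incoming or outgoing.
To obtain a count, we need an input at each vertex.

We consider rectangles $D=[-a,a]\times[-h,h]$ in oriented local coordinates $(x,y)$ on $B$, satisfying the following condition.

\vspace{.8em}
\noindent
{\it Condition $U(f)$}:
the function $x\circ f$ is a submersion on $f^{-1}(D)$, the horizontal sides of $D$ are disjoint from $\Gamma_f$, and the vertical sides contain no vertex.
\vspace{.8em}

The first requirement says that no edge or cusp in $D$ has a vertical tangent.
Each vertical segment which misses the vertices therefore determines a sequence of correspondences.
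We call this sequence a {\it slice}.
We identify the moduli spaces along each horizontal side by parallel transport, so that all the slices have the same endpoints.
Let $\bA_D$ and $\bB_D$ be the slices at the left and right sides.
The Floer group of $\partial D$ is then $\HF(\bA_D,\bB_D)$.

\begin{lem}\label{lem_vertex}
The Floer group of each vertex $v$ has a lowest class $\theta_v$.
If $D$ is a sufficiently small rectangle around $v$ satisfying $U(f)$, then $\theta_v\in\HF(\bA_D,\bB_D)$ is a standard isomorphism.
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem_vertex}]
Small rectangles satisfying $U(f)$ exist for every vertical direction which is not tangent to $\Gamma_f$ at $v$.
Let $D$ be one of them.
Since $x\circ f$ is a proper submersion, the preimages of the vertical segments form an isotopy of cobordisms in $X$.
By (M3), they all have the same correspondence $L$.

If $v$ is a cusp, one of $\bA_D,\bB_D$ is empty and the other has two members.
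If $v$ is a crossing, both have two members.
Lemma \ref{lem_compose} shows that each of these pairs has embedded and admissible composition $L$.
In the case of a cusp, $L$ is the diagonal.
Thus $\bA_D$ is simple, and there is a standard isomorphism from $\bA_D$ to $\bB_D$.
By Theorem \ref{thm_unique}, it is the lowest class of $\HF(\bA_D,\bB_D)$, which is the Floer group of $v$.
\end{proof}

A crossing can be traversed in four essentially different directions.
The point of Lemma \ref{lem_vertex} is that one class $\theta_v$ serves for all of them.

\begin{defn}
We define $\Phi(f,P)$ as the map of (Q1) for $Q(f,P)$, with $\theta_v$ inserted at each vertex $v$.
It is a linear map from the tensor product of the Floer groups of the incoming boundary circles to that of the outgoing ones.
If $X$ is closed, it is an element of $\Z/2$.
\end{defn}

For a rectangle $D$ satisfying $U(f)$, we apply the same definition to the part of $Q(f,P)$ in $D$, with $\partial D$ outgoing.
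This gives a class $\Phi_D(f)\in\HF(\bA_D,\bB_D)$.

\begin{lem}\label{lem_rectangle}
The class $\Phi_D(f)$ is a standard isomorphism.
Moreover, there is a standard isomorphism from $\bA_D$ to every slice of $D$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem_rectangle}]
We move a vertical segment from left to right, bending it slightly where necessary so that it passes one vertex at a time.
Between vertices the slice changes only by parallel transport.
By (Q1), passing a vertex $v$ multiplies the class obtained so far by the horizontal composition of $\theta_v$ with units.
This is a standard isomorphism by Lemma \ref{lem_vertex}.
\end{proof}

We are now ready to prove the main theorem.

\begin{thm}\label{thm_main}
Let $P$ be a $\PU(r)$-bundle on $X$.
\begin{enumerate}
\item[$\mathrm{(1)}$] Let $f_0,f_1:X\to B$ be good fibrations on whose regular fibers $P$ is coprime.
If $f_0$ and $f_1$ are homotopic relative to $\partial X$, then $\Phi(f_0,P)=\Phi(f_1,P)$.
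\item[$\mathrm{(2)}$] Let $f$ be such a fibration.
Let $C\subset\Int B$ be a union of disjoint circles which are transverse to $\Gamma_f$, miss the vertices, and divide $B$ into two connected parts.
Then $\Phi(f,P)$ is the composition along $C$ of the maps for the restrictions of $f$ over the two parts.
\end{enumerate}
\end{thm}

\begin{proof}[Proof of $\mathrm{(1)}$ of Theorem \ref{thm_main}]
We take a homotopy $f_t$ as in (2) of Theorem \ref{thm_GK}.
The moduli spaces form a local system on the set of pairs $(b,t)$ such that $b$ is a regular value of $f_t$.
By (M3), the correspondences along the edges are locally constant in $t$ as well.
On an interval without exceptional times, $\Gamma_{f_t}$ moves by an isotopy, so the quilted surfaces $Q(f_t,P)$ are isomorphic.
Such an isomorphism preserves lowest classes.
Hence $\Phi(f_t,P)$ is constant on the interval.

Let $t_0$ be an exceptional time, and let $b_0$ be the point over which the move takes place.
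There are at most three singular points of $f_{t_0}$ over $b_0$, and the differential has rank one at each of them.
We choose coordinates $(x,y)$ centered at $b_0$ so that none of the images of these differentials is vertical.
Then $x\circ f_t$ is a submersion over a neighborhood of $b_0$ for $t$ near $t_0$.

Near $b_0$, the critical values of $f_{t_0}$ lie in a cone $|y|\leq\kappa|x|$.
We take a small rectangle $D$ with $h>\kappa a$, and times $t_-<t_0<t_+$ sufficiently close to $t_0$.
Then $D$ satisfies $U(f_{t_-})$ and $U(f_{t_+})$, and outside $\Int D$ the graph moves by an isotopy for $t\in[t_-,t_+]$.
The two quilted surfaces are therefore isomorphic outside $D$.
In particular, they have the same outer slices $\bA_D$ and $\bB_D$.
By the gluing law in (Q1), it is sufficient to prove
\begin{equation}\label{eq_local}
\Phi_D(f_{t_-})=\Phi_D(f_{t_+})\in\HF(\bA_D,\bB_D).
\end{equation}

Both classes are standard isomorphisms by Lemma \ref{lem_rectangle}.
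By Theorem \ref{thm_unique}, the equality (\ref{eq_local}) holds if $\bA_D$ is simple.
By Lemma \ref{lem_rectangle} again, we only have to find one simple slice, for either $f_{t_-}$ or $f_{t_+}$.
We do this for each move.
\begin{enumerate}[(a)]
\item For a birth, the left slice is empty.
\item For a merge, a slice between the two cusps is empty.
\item For a flip, the left slice has one member.
\item When a cusp passes through an edge, one of the two outer slices meets only that edge, so it has one member.
\item For an $R_2$-move, the two edges occur in both orders among the slices of the picture with two crossings.
\item For an $R_3$-move, the slices of the two pictures are given by the two reduced words for the longest permutation of three letters.
Together they contain the three edges in all six orders.
\end{enumerate}
In (a)--(d) the indicated slice is simple by definition.
In (e) and (f), crossing a given edge upward either always lowers the genus or always raises it.
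We choose a slice in which the edges of the first kind come first.
This slice is simple by (1) of Lemma \ref{lem_compose}.
This proves (\ref{eq_local}), and hence the statement (1).
\end{proof}

\begin{proof}[Proof of $\mathrm{(2)}$ of Theorem \ref{thm_main}]
The surface $Q(f,P)$ is obtained by gluing the quilted surfaces of the two restrictions along the ends corresponding to $C$.
The inputs at the vertices are the same, so the statement follows from (Q1).
\end{proof}

\begin{defn}
Suppose that $X$ is closed.
Let $\alpha$ be a homotopy class of maps $X\to S^2$ such that $P$ is coprime on its fiber class.
We put $I(X,\alpha,P)=\Phi(f,P)\in\Z/2$, where $f$ is any good fibration in $\alpha$.
\end{defn}

Such a fibration exists by (1) of Theorem \ref{thm_GK}.
By Theorem \ref{thm_main}, {\it the number $I(X,\alpha,P)$ is well defined, and it is an invariant of the triple $(X,\alpha,P)$ under orientation-preserving diffeomorphisms}.
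In particular, it can be computed from any broken Lefschetz fibration in $\alpha$ with connected fibers, after wrinkling its Lefschetz singularities \cite{Lek}.

\begin{rem}
The ambiguity of the $R_2$-move does not enter the proof, and one can see directly why it is harmless.
Let $c,d$ be the two vanishing cycles in the highest fiber.
In large genus, the possible changes of monodromy are generated by the elements $t_\delta t_c^{-1}t_d^{-1}$, where $\delta$ bounds a pair of pants together with $c$ and $d$ \cite[Section 3]{Hay}.
Normalize the holonomies along $c$ and $d$ to be $1$ on $K_c\cap K_d$.
Then the holonomy along $\delta$ is also $1$ there, so these elements fix $K_c\cap K_d$ pointwise.
\end{rem}

\begin{rem}
Let $F$ be a connected framed surface in a closed manifold $X$, and suppose that $P$ is coprime on $F$.
The Pontryagin--Thom construction gives a map from the exterior of $F$ to the disk.
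Theorem \ref{thm_main} then assigns to $(X,F,P)$ an invariant in the Floer cohomology of the identity of $M(F)$, that is, in the quantum cohomology of $M(F)$ modulo $2$.
\end{rem}

\section{Fibrations with small fiber genera}\label{sec_small}

In this section, $X$ is closed and the base is $S^2$.

\subsection{Case 1: sphere fibers}

\begin{thm}\label{thm_vanish}
Suppose that $\alpha$ contains a map which has a $2$-sphere as a regular fiber.
Then $I(X,\alpha,P)=0$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm_vanish}]
Over a small disk this map is the projection $S^2\times D^2\to D^2$.
We apply (1) of Theorem \ref{thm_GK} over the complementary disk, and we obtain a good fibration $f\in\alpha$ with a sphere fiber.
One patch of $Q(f,P)$ is labeled by the empty manifold, so there are no quilts to count.
\end{proof}

\subsection{Case 2: torus fibers}

We now take $r=2$, so that $P$ is an $\SO(3)$-bundle.
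We first recall some facts about the $6$-manifold $M_2=M(\Sigma_2)$.
A non-separating curve $c\subset\Sigma_2$ determines two disjoint Lagrangian $3$-spheres in $M_2$, on which the holonomy along $c$ is $1$ and $-1$.
The group $H^1(\Sigma_2;\Z/2)$ acts on $M_2$ by symplectomorphisms, and a class exchanges the two spheres exactly when it is non-zero on $c$.
We also use the following two results.

\begin{enumerate}
\item[(T1)] (\cite{WWtri}.)
Up to Hamiltonian isotopy, the action of the Dehn twist $t_c$ on holonomies is the symplectic Dehn twist $\tau_V$ along the sphere $V$ on which the holonomy along $c$ is $-1$.
Depending on conventions it may instead be $\tau_V^{-1}$, but the sign is the same for all $c$.

\item[(T2)] (Seidel's exact triangle \cite{Sei}, in the monotone form of \cite{WWtri}, \cite{MW}.)
For an admissible Lagrangian $L'\subset M_2$, there is an exact triangle
\[
\HF(V,L')\otimes V\to L'\to\tau_V(L')
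\]
in the derived Fukaya category.
Consequently, if an admissible Lagrangian $L$ is disjoint from $V$, then multiplication by some class in $\HF(L',\tau_VL')$ is an isomorphism $\HF(L,L')\to\HF(L,\tau_VL')$.
\end{enumerate}

\begin{thm}\label{thm_elliptic}
Let $f:X\to S^2$ be a genus-$1$ Lefschetz fibration with at most one critical point in each fiber.
Suppose that $w_2(P)$ is odd on the regular fiber and even on every exceptional sphere contained in a fiber.
Then $I(X,[f],P)=1$ for at least one of the two orientations of $X$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm_elliptic}]
We wrinkle each Lefschetz singularity inside a neighborhood $N$ of its fiber \cite{Lek}.
This replaces it by a circle with three cusps, which encloses fibers of genus $2$.
Its vanishing cycles can be found as follows.
We perform a birth along a short arc which crosses the Lefschetz vanishing cycle $\delta$ once.
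The new circle has vanishing cycles $a,b\subset\Sigma_2$, where $a$ is disjoint from $\delta$ and $b$ meets $\delta$ once.
We push the Lefschetz singularity across the edge of $a$, and we sink it into the edge of $b$.
The resulting cycles are $a$, $b$ and $c=t_\delta^{\pm1}(b)$.
Since the construction is local, their cyclic order and the sign are the same for all the critical points.

The patch outside these circles is labeled by a point.
Hence $I(X,[f],P)$ is the product, over the critical points, of the numbers of holomorphic triangles of index zero in $M_2$ with sides on the spheres $L_a,L_b,L_c$ given by the three edges.
Any two of these spheres meet transversely in one point, by the proof of Lemma \ref{lem_compose}.
This point is the input $\theta_v$ at the corresponding cusp.

We claim that, up to symplectomorphism and Hamiltonian isotopy, the triple is
\[
(L_a,L_b,\tau_V^{\pm1}(L_b))\quad\text{with}\quad V\cap L_a=\emptyset,
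\]
and that the sign is the same for all the critical points.

Suppose first that $\delta$ is non-separating in the torus.
Then $a,b,c$ are linearly independent in $H_1(\Sigma_2;\Z/2)$.
Acting by $H^1(\Sigma_2;\Z/2)$, we can assume that $L_c=t_\delta^{\pm1}(L_b)$.
The curves $a$ and $\delta$ are disjoint with non-separating union.
If both had central holonomy, both commutators in (M1) would be trivial, which is impossible.
Hence the sphere $V$ for $\delta$ is disjoint from $L_a$.

Suppose next that $\delta$ is trivial in the torus.
Then $\delta$ is isotopic to $a$ in $\Sigma_2$.
We can assume that $L_a=\{A_1=1\}$ and $L_b=\{B_1=1\}$, so that $L_c$ is one of the two spheres $\{B_1A_1^{\pm1}=1\}$ and $\{B_1A_1^{\pm1}=-1\}$.
The neighborhood $N$ is homotopy equivalent to $T^2\vee S^2$, and $w_2(P)$ vanishes on the sphere.
Therefore $P|_N$ is pulled back from $T^2$, and it has a flat connection.
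The restriction of this connection to $\Sigma_2$ lies in $L_a\cap L_b\cap L_c$.
It follows that $L_c=\{B_1A_1^{\pm1}=1\}=t_a^{\pm1}(L_b)$.
The sphere $V=\{A_1=-1\}$ is disjoint from $L_a$.

In both cases the claim now follows from (T1).
The triple thus consists of $L_a$, $L'$ and $\tau_VL'$, where $L'$ is $L_b$ or $L_c$.
These three spheres appear around the triangle in a cyclic order which is the same for all the critical points.
Reversing the orientations of $X$ and of the base reverses this order and does not change the orientation of the fibers.
We can therefore assume that each triangle computes the product
\[
\HF(L_a,L')\otimes\HF(L',\tau_VL')\to\HF(L_a,\tau_VL').
\]
All three groups are $\Z/2$, and the product is non-zero by (T2).
Each number of triangles is thus odd.
This completes the proof of Theorem \ref{thm_elliptic}.
\end{proof}

\section{Application: Williams diagrams and exotic smooth structures}\label{sec_appl}

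A {\it simplified purely wrinkled fibration} is a good fibration $f:X\to S^2$ such that $\Gamma_f$ is a single circle without crossings.
Its {\it Williams diagram} is the cyclic sequence $(c_1,\ldots,c_n)$ of vanishing cycles in the higher fiber $\Sigma_g$ \cite{Wil2}, \cite{Hay}.
A bundle $P$ which is coprime on the fibers determines a central element $z_i$ for each $c_i$, as in (M2).

The surface $Q(f,P)$ consists of two disks, labeled by $M(\Sigma_g)$ and $M(\Sigma_{g-1})$.
Its $i$-th seam is labeled by the fibration of $K_{c_i}$ over $M(\Sigma_{g-1})$.
Consecutive fibrations agree on $K_{c_i}\cap K_{c_{i+1}}$, which is a section of both, and this determines how their bases are identified.
The quilted surface is therefore determined by the curves $c_i$ and the elements $z_i$.
Theorem \ref{thm_main} gives the following corollary.

\begin{cor}\label{cor_Williams}
The quilt count of a Williams diagram, decorated by the elements $z_i$, is equal to $I(X,[f],P)$.
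In particular, it is unchanged by every move of diagrams which is induced by a homotopy of the fibration.
This includes flip and slip, for every choice of the auxiliary data in the algorithm of \cite{Hay}.
\end{cor}

\begin{exmp}
Let $g=r=2$.
The lower disk is then labeled by a point.
The invariant is the number modulo $2$ of holomorphic $n$-gons of index zero in $M_2$, with a fixed domain, whose sides lie on the Lagrangian spheres of $c_1,\ldots,c_n$.
\end{exmp}

\begin{exmp}
In \cite[Section 6]{Hay}, diagrams $(d_0,\ldots,d_{2m+1},\ldots,d_1)$ of genus $k+m+1$ are obtained from the projection $S^2\times\Sigma_k\to S^2$ by a birth and $m$ applications of flip and slip.
For $k=0$ their counts vanish by Theorem \ref{thm_vanish}.
For $k=1$ the projection has a single patch, labeled by a point, so their counts are $1$ for all $m$ and $r$.
\end{exmp}

We finally show that the invariant depends on the smooth structure.
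For $n\geq2$, we put
\[
X_n=E(n)\#\overline{\CP^2},\qquad X_n'=\#(2n-1)\CP^2\#10n\overline{\CP^2}.
\]
These manifolds are homeomorphic \cite{Fre}.
Let $f:X_n\to S^2$ be the blow-up of a generic elliptic fibration at a point of a regular fiber.
We denote by $F$ the fiber class and by $e$ the exceptional class.
Since $F$ is primitive and $F\cdot e=0$, there is an $\SO(3)$-bundle $P$ such that $w_2(P)$ is odd on $F$ and even on $e$.

\begin{cor}\label{cor_exotic}
Give $X_n$ an orientation as in Theorem \ref{thm_elliptic}.
For every homeomorphism $\psi:X_n'\to X_n$, and either orientation of $X_n'$, we have
\[
I(X_n,[f],P)=1,\qquad I(X_n',[f\circ\psi],\psi^\ast P)=0.
\]
In particular, $I$ is not a topological invariant, and it shows that $X_n$ is not diffeomorphic to $X_n'$.
\end{cor}

\begin{proof}[Proof of Corollary \ref{cor_exotic}]
The first equality is Theorem \ref{thm_elliptic}.
The class $F'=\psi_\ast^{-1}(F)$ is primitive and has square zero.
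It is not characteristic, since $F\cdot e=0$ and $e\cdot e=-1$.
The manifold $X_n'$ is the connected sum of $S^2\times S^2$ with a simply connected manifold whose intersection form is indefinite.
By Wall's theorem \cite{Wall}, every primitive non-characteristic class in such a manifold is represented by a smoothly embedded sphere.

Let $f'$ be the Pontryagin--Thom map of a sphere representing $F'$, oriented so that $f'$ and $f\circ\psi$ have the same fiber class.
On a closed, simply connected, non-spin $4$-manifold, maps to $S^2$ are classified up to homotopy by their fiber classes \cite{KMT}.
Hence $f'$ is homotopic to $f\circ\psi$, and the second equality follows from Theorem \ref{thm_vanish}.
\end{proof}

That $X_n$ and $X_n'$ are not diffeomorphic is well known from gauge theory \cite{Don}.
Here it has been deduced from moves of fibrations and pseudoholomorphic curves, without any differential equation on the $4$-manifold.

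\end{document}
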